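\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{que}[thm]{Question}
\newtheorem{exe}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\tu}{\bigtriangleup}
\newcommand{\sm}{\smallsetminus}
\newcommand{\Supp}{\mathrm{Supp}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}
\title{A growth gap for commensurated subsets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F65, 20F69 (primary); 14E07, 20B07, 20E22, 60C05 (secondary)}

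\begin{abstract}
Let a finitely generated group act on a set, and let $A$ be a subset that differs from each of its translates by finitely many points. We prove that these differences are either bounded, or reach a constant times $n^{2/3}$ on the ball of radius $n$, for every $n$. Equivalently, unbounded orbits in CAT(0) cube complexes, of arbitrary dimension, grow at least like $n^{2/3}$. So the lower bound $\sqrt n$ given by random walks is never attained.

We deduce that every infinite transitive action has inverted orbit growth at least $cn^{2/3}$, and that every finitely generated permutational wreath product with infinitely many nontrivial lamps has growth at least $\exp(cn^{2/3})$. The proof takes the linear part of an optimization problem in random signs. We do not determine the best exponent, which lies between $2/3$ and $0.7675$.
\end{abstract}

\maketitle

\section{Introduction}

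\subsection{Foreword}
An action of a finitely generated group on a tree either has bounded orbits, or moves a vertex at linear speed along suitable words. For infinite-dimensional CAT(0) cube complexes this dichotomy fails, and one can ask how slow an unbounded action can be. The same question occurs in the study of intermediate growth, where groups of small growth are built from actions whose inverted orbits grow slowly.

In both settings a random word of length $n$ achieves $\sqrt n$, and the example of the infinite cyclic group shows that nothing more can be expected from random words. We show that a well-chosen word always achieves $n^{2/3}$.

\subsection{Commensurated subsets and their growth}
Throughout, $G$ is a group with a symmetric generating subset $S$. We write $|g|$ for the word length, $B(n)$ for the ball $\{g:|g|\le n\}$, and $V(n)$ for its cardinal. Logarithms are natural.

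\begin{defn}
Let $X$ be a $G$-set and $A\subseteq X$. Write
\[\ell_A(g)=|A\tu gA|,\qquad \beta_A(n)=\sup_{g\in B(n)}\ell_A(g).\]
The subset $A$ is \emph{commensurated} if $\ell_A$ takes finite values, and $\beta_A$ is then called its \emph{growth}. It is \emph{transfixed} if $A\tu A'$ is finite for some $G$-invariant subset $A'$.
\end{defn}

The functions $\ell_A$ are known as cardinal definite functions \cite{Cor}. By a theorem of Brailovsky, Pasechnik and Praeger \cite{BPP}, $A$ is transfixed if and only if $\ell_A$ is bounded.

\begin{exe}\label{firstex}~
\begin{enumerate}
\item For $\Z$ acting on itself, with $S=\{\pm1\}$ and $A=\N$, we have $\beta_A(n)=n$.
\item\label{excube} Let $G$ act on a CAT(0) cube complex with a base vertex $o$. Let $X$ be the set of half-spaces and $A$ the set of those containing $o$. Then $\ell_A(g)=2d(o,go)$, where $d$ is the combinatorial distance.
\item\label{exBE} There is an example with $S$ finite in which $\beta_A(n)$ has the order of $n^\alpha$, where $\alpha=0.7674\dots$ This is a reformulation of a theorem of Bartholdi and Erschler \cite{BE}; see \S\ref{s_BE}.
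\end{enumerate}
\end{exe}

\begin{que}\label{mainq}
Suppose that $S$ is finite and that $A$ is commensurated but not transfixed. Can the growth of $A$ be diffusive, that is, $\beta_A(n)=n^{1/2+o(1)}$?
\end{que}

I do not know a printed source for this exact formulation. Its special case for inverted orbits asks whether the construction of \cite{BE} can approach the threshold $\exp(\sqrt n)$ of Grigorchuk's gap conjecture \cite{Gri}.

\subsection{The gap}
The answer to Question \ref{mainq} is negative.

\begin{thm}\label{t_gap}
Suppose that $S$ is finite. Let $A$ be a commensurated subset of a $G$-set, and suppose that $A$ is not transfixed. Then for every $n\ge1$ we have
\[\beta_A(n)\ge\left(\frac{n^2}{32|S|}\right)^{1/3}.\]
\end{thm}

This follows from a local form of the theorem of \cite{BPP}, in which only words of bounded length have to be tested. Here $S$ is allowed to be infinite.

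\begin{thm}\label{t_local}
Let $X$ be a $G$-set, $A\subseteq X$, and let $r,n\ge1$ be integers with
\[n^2>32\,r^3\min(|S|,8r).\]
Suppose that $\ell_A(g)\le r$ for all $g\in B(n)$. Then there is a $G$-invariant subset $A'$ with $|A\tu A'|<8r$. In particular, $\ell_A<16r$ on all of $G$.
\end{thm}

Thus it is always enough to test words of length at most $16r^2+1$, and for arbitrary $S$ this quadratic order is optimal (Example \ref{e_transp}). For a fixed number of generators, the order drops to $r^{3/2}$.

\subsection{Cube complexes and birational groups}
By Example \ref{firstex}(\ref{excube}), Theorem \ref{t_gap} gives the following.

\begin{cor}\label{c_cube}
Suppose that $S$ is finite and that $G$ acts on a CAT(0) cube complex with unbounded orbits. Then for every vertex $o$ and every $n\ge1$, there is $g\in B(n)$ with
\[d(o,go)\ge\left(\frac{n^2}{256|S|}\right)^{1/3}.\]
\end{cor}

A group of birational transformations is \emph{pseudo-regularizable} if it is birationally conjugate to a group of pseudo-automorphisms of a variety, which need not be complete \cite{CC}.

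\begin{cor}[\S\ref{s_bir}]\label{c_bir}
Let $G$ be a finitely generated subgroup of $\mathrm{Bir}(\PP^d_\C)$ that is not pseudo-regularizable. Then there is $c>0$ such that, for every $n$, some element of $B(n)$ has degree at least $cn^{2/3}$.
\end{cor}

\subsection{Inverted orbits}\label{i_inv}
Let $X$ be a transitive $G$-set with a base point $o$. The \emph{inverted orbit} of a word $w=(s_1,\dots,s_n)$ in $S$ is
\[\OO(w)=\{o,\ s_1o,\ s_1s_2o,\ \dots,\ s_1\cdots s_no\}.\]
It consists of the points that pass through $o$ when $s_1^{-1},\dots,s_n^{-1}$ are applied to $X$ in this order. Let $\Delta(n)$ be the largest cardinal of $\OO(w)$ among words of length at most $n$.

\begin{thm}\label{t_inv}
Suppose that $S$ is finite.
\begin{enumerate}
\item\label{inv1} If $X$ is infinite, then for every $n\ge 1$ we have
\[\Delta(n)\ge\left(\frac{n^2}{256(|S|+1)}\right)^{1/3}.\]
\item\label{inv2} If $X$ has finite cardinal $N\ge2$, then $\OO(w)=X$ for some word $w$ of length at most
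\[\big\lceil 8\log N\big\rceil\cdot\big\lceil 6\sqrt{|S|+1}\;N^{3/2}\big\rceil.\]
\end{enumerate}
\end{thm}

For comparison, bringing the points to $o$ one at a time gives the orders $\sqrt n$ in (\ref{inv1}) and $N^2$ in (\ref{inv2}).

\subsection{Growth of groups}

\begin{cor}\label{c_growth}
Suppose that $S$ is finite and let $X$ be an infinite transitive $G$-set. Assume one of the following:
\begin{enumerate}
\item\label{gr1} $G$ includes a restricted direct product $\bigoplus_{x\in X}H_x$ of nontrivial subgroups such that $gH_xg^{-1}=H_{gx}$ for all $g$ and $x$;
\item\label{gr2} some element of $G$ acts on $X$ as a nontrivial finitely supported permutation.
\end{enumerate}
Then $V(n)\ge\exp(cn^{2/3})$ for some $c>0$ and all $n$.
\end{cor}

Case (\ref{gr1}) covers every finitely generated wreath product $H\wr_XQ$ with $H\ne1$ and $X$ infinite, since $Q$ then has an infinite orbit on $X$. In particular, no such group has growth $\exp(n^{1/2+o(1)})$.

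The method also shows that a slow commensurated subset forces the group to grow fast.

\begin{thm}\label{t_trade}
Under the assumptions of Theorem \ref{t_gap}, we have, for every $n\ge1$,
\[\beta_A(n)^2\,\log\big(2V(n)\big)\ge\frac{n^2}{256|S|}.\]
\end{thm}

For instance, if $\beta_A$ is unbounded and $\beta_A(n)=O(n^{3/4})$, then $V(n)\ge\exp(c\sqrt n)$ for some $c>0$.

\subsection{What remains open}
Let $\theta$ be the infimum of those $t$ such that some finitely generated group has a non-transfixed commensurated subset of growth $O(n^t)$. Theorem \ref{t_gap} and Example \ref{firstex}(\ref{exBE}) give
\[2/3\le\theta\le0.7674\dots\]
I have not been able to determine $\theta$, and I do not claim that $2/3$ is optimal. The gap conjecture for arbitrary groups is not settled here either.

\subsection{Outline}
Earlier work is discussed in \S\ref{s_hist}. The main construction is in \S\ref{s_smooth}. Theorems \ref{t_gap}, \ref{t_local} and \ref{t_trade} are deduced from it in \S\ref{s_gap}. Inverted orbits and growth of groups are treated in \S\ref{s_inv}. The proofs in \S\S\ref{s_smooth}--\ref{s_inv} use no outside result beyond elementary inequalities. Examples and the birational application are gathered in \S\ref{s_ex}.

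\section{Historical remarks}\label{s_hist}

Let us first list the closest results I am aware of.

\begin{enumerate}[leftmargin=*]
\item For a cyclic group, $\beta_A$ is bounded or linear. In cubical terms this is Haglund's theorem \cite{Hag}; see also \cite{Cor}. Sageev \cite{Sag} proved that a finitely generated group acting with unbounded orbits on a finite-dimensional CAT(0) cube complex contains a hyperbolic element, so orbits grow linearly in that case too.

\item Inverted orbits were introduced by Bartholdi and Erschler \cite{BE}, who used them to compute the first exact intermediate growth rates. Their exponent $\alpha$ is also the growth exponent of the first Grigorchuk group itself, by Erschler and Zheng \cite{EZ}.

\item The expected cardinal of the inverted orbit of a random word is a sum of non-return probabilities of the random walk on $X$; see for instance \cite{AV}. This yields a lower bound of order $\sqrt n$. In a related vein, Breuillard and Fujiwara \cite{BF} showed that, for isometries of a CAT(0) space, the joint minimal displacement of $S^n$ is at least a constant times $\sqrt n$ times that of $S$. To my knowledge, no general lower bound of order greater than $\sqrt n$ was known for $\Delta$ or for $\beta_A$.

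\item The commensurated subset used in Corollary \ref{c_bir} is due to Cantat and Cornulier \cite{CC}. For cyclic groups the corollary holds with a linear bound, as shown by Lonjou and Urech \cite{LU}.
\end{enumerate}

The proof borrows from the study of disordered systems. There, one compares the fluctuations of an optimal value with the probabilities that the optimizer uses each site, by means of Bessel-type inequalities; see Wehr and Aizenman \cite{WA}, and Newman and Piza \cite{NP} for first-passage percolation. We apply such an inequality to the difference between the optimal value and its translate by a generator, which is much smaller than the value itself.

\section{Smoothing a commensurated subset}\label{s_smooth}

In this section $S$ is finite and $X$ is a $G$-set. The group acts on real functions on $X$ by $(g\varphi)(x)=\varphi(g^{-1}x)$. We write $\langle\varphi,\psi\rangle=\sum_x\varphi(x)\psi(x)$ when one of the two functions is finitely supported. Note that $\langle g\varphi,\psi\rangle=\langle\varphi,g^{-1}\psi\rangle$.

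\subsection{Random signs and linear parts}
Let $\xi\in\{-1,1\}^X$ be a family of independent uniform signs. Its law is $G$-invariant. Call a real function $\Phi(\xi)$ \emph{local} if it depends on finitely many coordinates. The group acts on local functions by $(g\Phi)(\xi)=\Phi(g^{-1}\xi)$.

\begin{defn}
The \emph{linear part} of a local function $\Phi$ is the finitely supported function $\widehat\Phi:X\to\R$ given by
\[\widehat\Phi(x)=\E\big[\xi(x)\Phi(\xi)\big].\]
\end{defn}

We denote by $\xi^x$ the family obtained from $\xi$ by changing the sign at $x$, and we write $t_+=\max(t,0)$.

\begin{lem}\label{l_linear}
The map $\Phi\mapsto\widehat\Phi$ is linear and has the following properties.
\begin{enumerate}
\item\label{li1} If $\Phi(\xi)=\langle\varphi,\xi\rangle$ with $\varphi$ finitely supported, then $\widehat\Phi=\varphi$.
\item\label{li2} We have $\|\widehat\Phi\|_2^2\le\E[\Phi^2]$.
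\item\label{li3} We have $\widehat{g\Phi}=g\widehat\Phi$ for all $g\in G$.
\item\label{li4} We have $|\widehat\Phi(x)|\le\E\big[(\Phi(\xi)-\Phi(\xi^x))_+\big]$ for all $x\in X$.
\end{enumerate}
\end{lem}
\begin{proof}
The coordinates $\xi(x)$ are orthonormal. This gives (\ref{li1}), and (\ref{li2}) is Bessel's inequality. For (\ref{li3}), set $\eta=g^{-1}\xi$. It has the same law as $\xi$, and $\xi(x)=\eta(g^{-1}x)$. Hence
\[\widehat{g\Phi}(x)=\E\big[\eta(g^{-1}x)\Phi(\eta)\big]=\widehat\Phi(g^{-1}x).\]
For (\ref{li4}), set $D(\xi)=\Phi(\xi)-\Phi(\xi^x)$. The map $\xi\mapsto\xi^x$ preserves the law and changes the signs of $\xi(x)$ and $D$. So $\widehat\Phi(x)=\frac12\E[\xi(x)D]$ and $\frac12\E|D|=\E[D_+]$.
\end{proof}

The next lemma is a standard estimate. It is only needed for Theorem \ref{t_trade}.

\begin{lem}\label{l_max}
Let $\varphi_1,\dots,\varphi_k$ be finitely supported functions with $\|\varphi_i\|_2^2\le r$, where $r>0$. Then
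\[\E\Big[\max_i\,\langle\varphi_i,\xi\rangle^2\Big]\le4r\log(2k).\]
\end{lem}
\begin{proof}
Write $Y_i=\langle\varphi_i,\xi\rangle$. Since $\cosh t\le e^{t^2/2}$, we have $\E[e^{tY_i}]\le e^{rt^2/2}$ for all real $t$. Let $Z$ be an independent standard Gaussian variable. Then
\[\E\big[e^{Y_i^2/4r}\big]=\E\big[e^{ZY_i/\sqrt{2r}}\big]\le\E\big[e^{Z^2/4}\big]=\sqrt2.\]
By Jensen's inequality, $\exp\big(\E[\max_iY_i^2]/4r\big)\le\sum_i\E\big[e^{Y_i^2/4r}\big]\le2k$.
\end{proof}

\subsection{The construction}
We now perturb the indicator function of $A$ into a function that is almost invariant in the $\ell^2$ sense.

\begin{prop}\label{p_smooth}
Let $A\subseteq X$, and let $r,n\ge1$ be integers such that $\ell_A\le r$ on $B(n)$. Then there exist a finitely supported function $v:X\to\R$ and a probability measure $\mu$ on $B(n)$ with the following properties.
\begin{enumerate}
\item\label{sm1} For every $x\in X$, we have $|v(x)|\le2\mu\{g:x\in A\tu gA\}$. In particular, $\|v\|_1\le2r$.
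\item\label{sm2} For every $s\in S$, the function $u=1_A+v$ satisfies
\[\|su-u\|_2^2\le\frac{\min\big(r^2,\ 8r\log(2V(n))\big)}{n^2}.\]
\end{enumerate}
\end{prop}
\begin{proof}
Set $b(g)=1_{gA}-1_A$. This function takes values in $\{-1,0,1\}$, its support is $A\tu gA$, and
\begin{equation}\label{cocycle}
b(gh)=b(g)+g\,b(h).
\end{equation}
For $g\in B(n)$ and $0\le j\le n$, define local functions
\[L_g(\xi)=\langle b(g),\xi\rangle,\qquad M_j=\max_{g\in B(j)}L_g,\qquad W=\frac1n\sum_{j=0}^{n-1}M_j.\]
We have $0=M_0\le M_1\le\dots\le M_n\le r$. We take $v=\widehat W$.

(\ref{sm1}) Fix a total order on $B(n)$, and let $g_j(\xi)$ be the first element of $B(j)$ at which the maximum $M_j(\xi)$ is attained. For $g=g_j(\xi)$ we have
\[M_j(\xi^x)\ge L_g(\xi^x)\ge M_j(\xi)-2|b(g)(x)|.\]
By Lemma \ref{l_linear}(\ref{li4}), $|\widehat{M_j}(x)|$ is therefore at most twice the probability that $x\in A\tu g_j(\xi)A$. Let $\mu$ be the law of $g_j(\xi)$, where $j$ is uniform in $\{0,\dots,n-1\}$ and independent of $\xi$. Averaging over $j$ gives the pointwise bound. Summing it over $x$ gives
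\[\|v\|_1\le2\sum_g\mu(g)\ell_A(g)\le2r.\]

(\ref{sm2}) Let $s\in S$ and $j<n$. By (\ref{cocycle}), we have $L_{sg}=L_s+sL_g$ for $g\in B(j)$. Since $sB(j)\subseteq B(j+1)$, taking the maximum over $g$ yields
\[L_s+sM_j\le M_{j+1}.\]
Define $R_s=L_s+sW-W$. Subtract $M_j$ from both sides of the last inequality and average over $j$. The right-hand side telescopes, and we obtain
\[R_s\le M_n/n.\]
The same holds for $s^{-1}\in S$. By (\ref{cocycle}) we have $sL_{s^{-1}}=-L_s$, and hence $sR_{s^{-1}}=-R_s$. Therefore
\begin{equation}\label{twosided}
-\frac{sM_n}{n}\le R_s\le\frac{M_n}{n}.
\end{equation}

By Lemma \ref{l_linear}(\ref{li1}) and (\ref{li3}), the linear part of $R_s$ is
\[\widehat{R_s}=b(s)+sv-v=su-u.\]
So $\|su-u\|_2^2\le\E[R_s^2]$, by Lemma \ref{l_linear}(\ref{li2}). On the one hand, (\ref{twosided}) gives $|R_s|\le r/n$. On the other hand, it gives $R_s^2\le\big(M_n^2+(sM_n)^2\big)/n^2$. Since $\|b(g)\|_2^2=\ell_A(g)\le r$ on $B(n)$, Lemma \ref{l_max} then yields
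\[\E[R_s^2]\le\frac{2\,\E[M_n^2]}{n^2}\le\frac{8r\log(2V(n))}{n^2}.\qedhere\]
\end{proof}

\begin{rem}
Averaging $1_A$ along a lazy random walk gives a function $u$ for which $\|su-u\|_2^2$ is at most of order $r/n$. Proposition \ref{p_smooth} gives the square of this quantity. This is the source of the exponent $2/3$.
\end{rem}

\section{From almost invariant functions to invariant subsets}\label{s_gap}

\subsection{An estimate along paths}
We view $X$ as a Schreier graph, with an edge from $x$ to $sx$ for all $x\in X$ and $s\in S$.

\begin{lem}\label{l_path}
Let $u:X\to\R$ satisfy $\|su-u\|_2\le\varepsilon$ for all $s\in S$. If $x,y\in X$ are at distance at most $k$, then
\[|u(x)-u(y)|^2\le k\min(|S|,k)\,\varepsilon^2.\]
\end{lem}
\begin{proof}
Let $x=x_0,\dots,x_m=y$ be a shortest path, with $m\le k$ and $x_i=s_ix_{i-1}$. Then $u(x_i)-u(x_{i-1})=(u-s_iu)(x_i)$. The $x_i$ are distinct, so for each $s\in S$ we have
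\[\sum_{i:\,s_i=s}|u(x_i)-u(x_{i-1})|^2\le\varepsilon^2.\]
At most $\min(|S|,k)$ different labels occur. We conclude by summing over these labels and applying the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{prop}\label{p_alt}
Suppose that $S$ is finite. Let $A\subseteq X$, and let $r,n\ge1$ be integers such that $\ell_A\le r$ on $B(n)$. Suppose that no $G$-invariant subset $A'$ satisfies $|A\tu A'|<8r$. Then
\[n^2\le32\,r\,\min(|S|,8r)\,\min\big(r^2,\ 8r\log(2V(n))\big).\]
\end{prop}
\begin{proof}
Take $u=1_A+v$ from Proposition \ref{p_smooth}, and set
\[F=\{x:|v(x)|>1/4\},\qquad P=A\sm F,\qquad Q=X\sm(A\cup F).\]
Since $\|v\|_1\le2r$, we have $|F|<8r$. Moreover, $u\ge3/4$ on $P$ and $u\le1/4$ on $Q$.

Let $A'$ be the union of the orbits meeting $P$. If $A'$ were disjoint from $Q$, we would have $A\tu A'\subseteq F$, which is excluded. So some path joins $P$ to $Q$. Choose a shortest one. Its interior vertices are distinct and belong neither to $P$ nor to $Q$, so they belong to $F$. Its length is thus at most $|F|+1\le8r$. The values of $u$ at its endpoints differ by at least $1/2$. By Lemma \ref{l_path} and Proposition \ref{p_smooth}(\ref{sm2}),
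\[\frac14\le8r\min(|S|,8r)\,\frac{\min\big(r^2,\ 8r\log(2V(n))\big)}{n^2}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{t_gap} and \ref{t_trade}]
Since $A$ is not invariant, $r=\beta_A(n)$ is a positive integer. Proposition \ref{p_alt} gives both $n^2\le32|S|r^3$ and $n^2\le256|S|r^2\log(2V(n))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_local}]
If $S$ is finite, this is the contrapositive of Proposition \ref{p_alt}. In general, for a finite symmetric subset $T$ of $S$, let $\mathcal K_T$ be the set of $\langle T\rangle$-invariant subsets $A'$ of $X$ such that $|A\tu A'|<8r$. It is closed in the compact space $\{0,1\}^X$. It is nonempty by the finite case, applied to $\langle T\rangle$ and its generating subset $T$. Since $\mathcal K_{T\cup T'}=\mathcal K_T\cap\mathcal K_{T'}$, all the $\mathcal K_T$ have a common element $A'$, and $A'$ is $G$-invariant. Finally, $\ell_A(g)\le2|A\tu A'|<16r$ for every $g\in G$.
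\end{proof}

\section{Inverted orbits and growth of groups}\label{s_inv}

In this section $S$ is finite, and $X$ is a transitive $G$-set with base point $o$, as in \S\ref{i_inv}.

\subsection{Doubling}\label{s_double}
Let $\Gamma=(\Z/2\Z)\wr_XG$. Its elements are the pairs $(f,g)$, where $g\in G$ and $f:X\to\Z/2\Z$ is finitely supported, and the product is $(f,g)(f',g')=(f+gf',gg')$. It is generated by $T=S\cup\{t\}$, where $t=(1_{\{o\}},1)$. It acts transitively on $Y=X\times\Z/2\Z$ by
\[(f,g)(x,i)=\big(gx,\ i+f(gx)\big).\]
Set $A=X\times\{0\}$. Then $(f,g)A$ is the graph of $f$, so
\begin{equation}\label{graph}
A\tu(f,g)A=\Supp(f)\times\Z/2\Z.
\end{equation}
In particular, $A$ is commensurated. Its growth is measured with respect to $T$.

\begin{lem}\label{l_double}
If $(f,g)$ has length at most $n$ with respect to $T$, then $\Supp(f)\subseteq\OO(w)$ for some word $w$ in $S$ of length at most $n$. Moreover,
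\[\beta_A(n)\le2\Delta(n)\le\beta_A(2n+1).\]
\end{lem}
\begin{proof}
Every word in $T$ has the form $t^{e_0}s_1t^{e_1}\cdots s_mt^{e_m}$ with $s_i\in S$. Its value is $(f,s_1\cdots s_m)$, where
\[f=\sum_{i=0}^me_i\,1_{\{s_1\cdots s_io\}}.\]
This proves the first assertion, and the left-hand inequality follows by (\ref{graph}). Conversely, given $w=(s_1,\dots,s_m)$, take $e_i=1$ when the point $s_1\cdots s_io$ occurs for the first time, and $e_i=0$ otherwise. Then $\Supp(f)=\OO(w)$, which gives the right-hand inequality.
\end{proof}

\subsection{Proof of Theorem \ref{t_inv}}
(\ref{inv1}) The only $\Gamma$-invariant subsets of $Y$ are $\emptyset$ and $Y$. So $A$ is not transfixed when $X$ is infinite. By Theorem \ref{t_gap} and Lemma \ref{l_double},
\[n^2\le32(|S|+1)\beta_A(n)^3\le256(|S|+1)\Delta(n)^3.\]

(\ref{inv2}) Set $n=\lceil6\sqrt{|S|+1}\,N^{3/2}\rceil$, and apply Proposition \ref{p_smooth} to $A\subseteq Y$ with $r=2N$. The Schreier graph $Y$ is connected and has $2N$ vertices. By Lemma \ref{l_path}, for every $x\in X$ we have
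\[|u(x,0)-u(x,1)|^2\le2N(|S|+1)\frac{4N^2}{n^2}<\frac14.\]
Since $u(x,0)-u(x,1)=1+v(x,0)-v(x,1)$, it follows that $|v(x,0)|+|v(x,1)|\ge1/2$. By Proposition \ref{p_smooth}(\ref{sm1}) and (\ref{graph}),
\[\mu\{(f,g):x\in\Supp(f)\}\ge1/8\qquad\text{for every }x\in X.\]
Now let $K\subseteq X$. Summing over $x\in K$ and using Lemma \ref{l_double}, we find a word $w'$ in $S$, of length at most $n$, with $|\OO(w')\cap K|\ge|K|/8$.

If a word $w$ has value $g$ in $G$, then $\OO(ww')=\OO(w)\cup g\OO(w')$. Apply the above to $K=g^{-1}(X\sm\OO(w))$. This shows that, by appending at most $n$ letters to $w$, we can multiply the cardinal of $X\sm\OO(w)$ by at most $7/8$. Start from the empty word and do this $k=\lceil8\log N\rceil$ times. The number of remaining points is at most $N(7/8)^k<Ne^{-k/8}\le1$, hence is zero.\qed

\subsection{Proof of Corollary \ref{c_growth}}
In case (\ref{gr1}), choose $h\in H_o\sm\{1\}$. In case (\ref{gr2}), let $h$ act with nonempty finite support $\Sigma$, and choose the base point $o$ in $\Sigma$.

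Let $w=(s_1,\dots,s_m)$ be a word with $m\le n$ and $|\OO(w)|=\Delta(n)$. Write $g_i=s_1\cdots s_i$ and $h_i=g_ihg_i^{-1}$ for $0\le i\le m$. For $I\subseteq\{0,\dots,m\}$, let $p_I$ be the product of the $h_i$ for $i\in I$, in increasing order. The element $p_Ig_m$ is obtained by inserting copies of $h$ into $w$, so its length is at most $n+(n+1)|h|$. We look for a large set $J$ of indices such that the $p_I$, for $I\subseteq J$, are pairwise distinct.

In case (\ref{gr1}), let $J$ be the set of those $i$ at which the point $g_io$ occurs for the first time. The $h_i$, for $i\in J$, are nontrivial elements of distinct factors $H_{g_io}$. So $J$ has the required property, and $|J|=\Delta(n)$.

In case (\ref{gr2}), define $J$ inductively by the rule
\[j\in J\iff g_jo\notin\bigcup_{i\in J,\ i<j}g_i\Sigma.\]
Then $\OO(w)\subseteq\bigcup_{j\in J}g_j\Sigma$, so $|J|\ge\Delta(n)/|\Sigma|$. Suppose that $p_I=p_{I'}$ for distinct $I,I'\subseteq J$. Let $j$ be the largest element of $I\tu I'$, say $j\in I$. After cancelling the common factors on the right, we can express $h_j$ as a product of elements $h_i^{\pm1}$ with $i\in J$ and $i<j$. All of these fix $g_jo$, while $h_j$ does not. This is a contradiction.

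In both cases, we obtain a constant $c'>0$ such that
\[V\big(n+(n+1)|h|\big)\ge2^{c'\Delta(n)}\qquad\text{for all }n.\]
We conclude by Theorem \ref{t_inv}(\ref{inv1}).\qed

\section{Examples and complements}\label{s_ex}

\subsection{A commensurated subset of sublinear growth}\label{s_BE}
Let $G$ be the first Grigorchuk group with its four standard generators. Let $X$ be the orbit of the ray $o=111\cdots$ in the boundary of the binary tree. Let $\eta$ be the real root of $z^3+z^2+z-2$, and set
\[\alpha=\frac{\log2}{\log(2/\eta)}=0.7674\dots\]
Bartholdi and Erschler \cite{BE} proved that $\Delta(n)/n^\alpha$ stays between two positive constants for this action. By Lemma \ref{l_double}, the same holds for $\beta_A(n)/n^\alpha$, where $A$ is the subset of \S\ref{s_double}. This justifies Example \ref{firstex}(\ref{exBE}). It also shows that the exponent $2/3$ in Theorems \ref{t_gap} and \ref{t_inv}(\ref{inv1}) cannot be replaced by any number greater than $\alpha$.

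The $k$-th level of the tree is a quotient of the $G$-set $X$, of cardinal $N=2^k$. A word whose inverted orbit covers this level therefore has length at least $cN^{1/\alpha}$. So the exponent $3/2$ in Theorem \ref{t_inv}(\ref{inv2}) cannot be lowered below $1/\alpha=1.303\dots$

\subsection{The role of the assumptions}

\begin{exe}[Infinitely many generators]\label{e_transp}
Let $G$ be the group of finitely supported permutations of $\Z$, let $S$ be the set of transpositions $(i,i+1)$, and let $A=\{0,1,2,\dots\}$. Then $A$ is not transfixed. For $g\in G$, the sets $gA\sm A$ and $A\sm gA$ have the same cardinal $k$. A point leaving $A$ and a point entering $A$ always form an inversion of $g$, so $|g|\ge k^2$. Hence $\beta_A(n)\le2\sqrt n$.

Thus the exponent $2/3$ requires a finite generating subset. Moreover, for arbitrary $S$, the radius $16r^2+1$ given by Theorem \ref{t_local} cannot be replaced by $\lfloor r^2/4\rfloor$.
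\end{exe}

\begin{exe}[Real-valued functions]
Fix $0<a<1$. Define $\varphi$ on $\Z$ by $\varphi(x)=x^{a-1}$ for $x\ge1$ and $\varphi(x)=0$ otherwise. The $\ell^1$-distance between $\varphi$ and its translate by $n\ge1$ is $2\sum_{x=1}^nx^{a-1}$, which has the order of $n^a$. So there is no such gap for general isometric actions on $\ell^1$. In the proof of Proposition \ref{p_alt}, it is essential that $1_A$ takes only the values $0$ and $1$.
\end{exe}

\subsection{Birational groups}\label{s_bir}
We use the following results of Cantat and Cornulier \cite{CC}. The group $\mathrm{Bir}(\PP^d_\C)$ acts on a set that includes the set $A$ of irreducible hypersurfaces of $\PP^d_\C$. For this action, $\ell_A(g)$ is the number of irreducible hypersurfaces contracted by $g$, plus the number of those contracted by $g^{-1}$. A subgroup transfixes $A$ if and only if it is pseudo-regularizable.

\begin{proof}[Proof of Corollary \ref{c_bir}]
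If $g$ has degree $\delta$, its Jacobian determinant is a nonzero form of degree $(d+1)(\delta-1)$, and it vanishes on every contracted hypersurface. Let $D(n)$ be the largest degree of an element of $B(n)$. Since $B(n)$ is symmetric, we have $\beta_A(n)\le2(d+1)(D(n)-1)$. By Theorem \ref{t_gap},
\[D(n)\ge1+\frac1{2(d+1)}\left(\frac{n^2}{32|S|}\right)^{1/3}.\qedhere\]
\end{proof}

\begin{thebibliography}{BPP}

\bibitem[AV]{AV} G. Amir, B. Vir\'ag. Speed exponents of random walks on groups. Int. Math. Res. Not. (2017), no. 9, 2567--2598.

\bibitem[BE]{BE} L. Bartholdi, A. Erschler. Growth of permutational extensions. Invent. Math. 189 (2012), 431--455.

\bibitem[BF]{BF} E. Breuillard, K. Fujiwara. On the joint spectral radius for isometries of non-positively curved spaces and uniform growth. Ann. Inst. Fourier 71 (2021), 317--391.

\bibitem[BPP]{BPP} L. Brailovsky, D. Pasechnik, C. Praeger. Subsets close to invariant subsets for group actions. Proc. Amer. Math. Soc. 123 (1995), 2283--2295.

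\bibitem[CC]{CC} S. Cantat, Y. Cornulier. Commensurating actions of birational groups and groups of pseudo-automorphisms. J. \'Ec. polytech. Math. 6 (2019), 767--809.

\bibitem[Cor]{Cor} Y. Cornulier. Group actions with commensurated subsets, wallings and cubings. arXiv:1302.5982.

\bibitem[EZ]{EZ} A. Erschler, T. Zheng. Growth of periodic Grigorchuk groups. Invent. Math. 219 (2020), 1069--1155.

\bibitem[Gri]{Gri} R. Grigorchuk. On the gap conjecture concerning group growth. Bull. Math. Sci. 4 (2014), 113--128.

\bibitem[Hag]{Hag} F. Haglund. Isometries of CAT(0) cube complexes are semi-simple. Ann. Math. Qu\'e. 47 (2023), 249--261.

\bibitem[LU]{LU} A. Lonjou, C. Urech. Actions of Cremona groups on CAT(0) cube complexes. Duke Math. J. 170 (2021), 3703--3743.

\bibitem[NP]{NP} C. Newman, M. Piza. Divergence of shape fluctuations in two dimensions. Ann. Probab. 23 (1995), 977--1005.

\bibitem[Sag]{Sag} M. Sageev. Ends of group pairs and non-positively curved cube complexes. Proc. London Math. Soc. (3) 71 (1995), 585--617.

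\bibitem[WA]{WA} J. Wehr, M. Aizenman. Fluctuations of extensive functions of quenched random couplings. J. Stat. Phys. 60 (1990), 287--306.

\end{thebibliography}

\end{document}
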